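\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{thm}{Theorem}

\title{Urysohn Width of Spheres and Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Urysohn $(n-1)$-width of the unit $n$-sphere is $\arccos(-1/\lceil n/2\rceil)$. For $k<n$ and $m=\lfloor (n+1)/(n+1-k)\rfloor$, we show that the $k$-width is $\arccos(-1/m)$ whenever $m+1$ is a prime power, in particular whenever $k<\frac45(n+1)$, and we find the corresponding widths of Euclidean balls. For every other value of $m$ we give examples in which this formula fails.
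\end{abstract}

\section{Introduction}

Urysohn introduced his widths in the 1920's as a quantitative form of covering dimension \cite{alexandroff}, and through the work of Gromov \cite{gromov83,gromov88} they became a standard measure of the size of a Riemannian manifold. They are usually estimated only up to a constant factor, and few exact values are known. Even for the round sphere the computation has remained open, although the problem goes back at least to the 1971 note of Tikhomirov and Tumarkin \cite{tt}.

Let us fix the terminology. All maps between spaces are continuous.

\begin{definition}
For a map $f:X\to P$ from a metric space, its \emph{width} $\W(f)$ is the supremum of $d(x,x')$ over the pairs with $f(x)=f(x')$.
\end{definition}

\begin{definition}
For a compact metric space $X$, the \emph{Urysohn $k$-width} $\UW_k(X)$ is the infimum of $\W(f)$ over all maps $f:X\to P^k$ to simplicial complexes of dimension at most $k$.
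\end{definition}

Throughout the paper $N=n+1$, the unit ball $B^N\subset\R^N$ has the Euclidean metric, and its boundary $S^n$ has the angular metric. The vertices of a regular $m$-simplex inscribed in $S^{m-1}$ are at angular and Euclidean distances
$$\theta_m:=\arccos\Bigl(-\frac1m\Bigr)\qquad\text{and}\qquad \lambda_m:=\sqrt{2+\frac2m}.$$

Two families of exact values are classical. By Shchepin's Borsuk--Ulam theorem for maps to complexes, $\UW_k(S^n)=\pi$ and $\UW_k(B^N)=2$ when $2k\leqslant n$, and this range is optimal (\cite{shchepin}, see also \cite{ij}). At the other end, $\UW_{N-1}(B^N)=\lambda_N$ (see \cite{tikhomirov} and \cite{akv}, Remark 6.10). Akopyan, Karasev and Volovikov point out in \cite{akv} that the widths of the ball are unknown for $N/2<k<N-1$; estimates for them were given by Gournay \cite{gournay}. For the codimension one width of the sphere, \cite{akv} records the bound $\UW_{n-1}(S^n)\geqslant\theta_n$, which is slightly better than the bound $\theta_{n+1}$ coming from the filling radius \cite{katz}.

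Our first theorem gives the exact value of this last quantity.

\begin{thm}\label{codim1}
For every $n\geqslant1$ we have
$$\UW_{n-1}(S^n)=\arccos\Bigl(-\frac1{\lceil n/2\rceil}\Bigr).$$
\end{thm}

\noindent{\bf Theorem~\ref{codim1}'.} For every $N\geqslant 2$ we have $\UW_{N-2}(B^N)=\lambda_{\lfloor N/2\rfloor}$.

\medskip
For general $k$ the answer involves arithmetic:

\begin{thm}\label{steps}
Let $0\leqslant k<n$, let $m=\lfloor N/(N-k)\rfloor$, and let $q$ be the least prime power greater than $m$. Then
$$\theta_{q-1}\leqslant\UW_k(S^n)\leqslant\theta_m.$$
In particular, $\UW_k(S^n)=\theta_m$ if $m+1$ is a prime power.
\end{thm}

\noindent{\bf Theorem~\ref{steps}'.} In the same setting $\lambda_{q-1}\leqslant \UW_k(B^N)\leqslant\lambda_m$. In particular, $\UW_k(B^N)=\lambda_m$ if $m+1$ is a prime power.

\medskip
So the widths go down in long flat steps as $k$ grows. Here are the first four steps, of which the first is Shchepin's theorem:
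$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
k/N & [0,\frac12) & [\frac12,\frac23) & [\frac23,\frac34) & [\frac34,\frac45)\\ \hline
\UW_k(S^n),\ k<n & \pi & 2\pi/3 & \arccos(-1/3) & \arccos(-1/4)\\
\UW_k(B^N) & 2 & \sqrt3 & \sqrt{8/3} & \sqrt{5/2}
\end{array}$$
Since $q/m\to1$ as $m\to\infty$ by the prime number theorem, we also get
$$\UW_k(S^n)=\frac\pi2+(1+o(1))\frac{N-k}{N}\qquad\text{as } k/N\to1,\ k<n.$$

The value in theorem~\ref{codim1} is again $\theta_m$, with no condition on $m$. One may therefore suspect that the prime powers in theorem~\ref{steps} are a defect of the proof. They are not:

\begin{thm}\label{counter}
Suppose that $q=m+1\geqslant 6$ is not a prime power. Let $D$ and $\ell$ be positive integers with $q\ell<D\leqslant(q+1)\ell-3$, and put $N=mD$ and $k=(m-1)D+\ell$. Then $\lfloor N/(N-k)\rfloor=m$, but
$$\UW_k(S^n)<\theta_m\qquad\text{and}\qquad\UW_k(B^N)<\lambda_m.$$
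\end{thm}

Such $D$ exist for every $\ell\geqslant4$. For example, $\UW_{104}(S^{124})<\theta_5$. Thus the formula $\UW_k(S^n)=\theta_m$ holds for all pairs $k<n$ with a given value of $m$ if and only if $m+1$ is a prime power. When $m+1$ is not a prime power and $k\leqslant n-2$, we do not determine the exact width. Theorems~\ref{codim1} and~\ref{steps} give all the widths of $S^n$ for $n\leqslant13$, and the first one they miss is $\UW_{12}(S^{14})$.

Let us say where the methods come from. The lower bound in theorem~\ref{steps} adapts the surgery argument of Berdnikov and Isley (\cite{bi}, Lemmas 2--4). They extend a map to a $k$-complex over a filled-in region $A$, without raising the dimension of the target and without merging old fibers, by showing that the fundamental class of $\partial A$ dies in the target. We do this for $A=B^N$. In our range of dimensions the extension exists only on the level of chains, but that is enough to let the points of a configuration move inside the ball, where the dimension count is sharp. We then conclude by localization in equivariant cohomology, as \"Ozaydin \cite{ozaydin} and Volovikov \cite{volovikov96} did for the topological Tverberg theorem; see \cite{volovikov05} for related coincidence theorems. Theorem~\ref{codim1} uses Gromov's fiber contraction (\cite{gromov88}; compare \cite{bi}, Lemma 7), applied to joins of fibers. Theorem~\ref{counter} relies on an equivariant map of Avvakumov, Karasev and Skopenkov \cite{aks}, and the way we use it to remove multiple points is in the spirit of Mabillard and Wagner \cite{mw}.

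Section~\ref{upper_section} contains the upper bounds for all $k$. The lower bounds of theorem~\ref{steps} and theorem~\ref{codim1} occupy Sections~\ref{prime_section} and~\ref{codim_section}, respectively. The examples of theorem~\ref{counter} are built in Section~\ref{counter_section}.

\section{Upper Bound: collapsing rays}\label{upper_section}

Let $v_1,\dots,v_{m+1}\in\R^m$ be unit vectors with $\langle v_i,v_j\rangle=-1/m$ for $i\neq j$; their sum is zero. Let $T\subset\R^m$ be the union of the hyperplanes $(v_i-v_j)^\perp$, a polyhedron of dimension $m-1$. We start from a version of the known map that realizes $\UW_{m-1}(B^m)$ (compare \cite{gournay}, Lemma 3.3). What matters is that its fibers satisfy a homogeneous inequality, which survives taking products.

\begin{lem}\label{rays}
There is a map $h:\R^m\to T$ such that $h^{-1}(0)$ is the union of the rays $\R_{\geqslant0}v_j$, and
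$$h(x)=h(x')\quad\Longrightarrow\quad\langle x,x'\rangle\geqslant|h(x)|^2-\frac{|x||x'|}{m}.$$
\end{lem}

\begin{proof}
Define
$$h(x):=x-\sum_jt_j(x)v_j,\qquad t_j(x):=\frac m{m+1}\max\Bigl(0,\ \langle x,v_j\rangle-\max_{i\neq j}\langle x,v_i\rangle\Bigr).$$
At most one $t_j(x)$ is non-zero. Subtracting $tv_j$ from $x$ lowers $\langle x,v_j\rangle$ by $t$ and raises every other $\langle x,v_i\rangle$ by $t/m$. So $h$ moves $x$ in the direction $-v_j$ until the largest of these products ties with the second largest. This shows that $h(x)\in T$ and gives the description of $h^{-1}(0)$.

Suppose $h(x)=h(x')=y$, and let $\mu=\max_j\langle y,v_j\rangle\geqslant0$. Then $x=y+tv_i$ and $x'=y+t'v_j$, where $t,t'\geqslant0$ and $\langle y,v_i\rangle=\langle y,v_j\rangle=\mu$. Hence
$$\langle x,x'\rangle=|y|^2+(t+t')\mu+tt'\langle v_i,v_j\rangle\geqslant|y|^2-\frac{tt'}m.$$
Finally, $t\leqslant\mu+t=\langle x,v_i\rangle\leqslant|x|$, and likewise $t'\leqslant|x'|$.
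\end{proof}

\begin{proof}[Proof of the upper bounds in theorems~\ref{codim1}, \ref{codim1}', \ref{steps} and \ref{steps}']
Put $D=N-k$ and write $N=mD+s$ with $s\geqslant0$. Consider
$$f=h\times\dots\times h\times\mathrm{id}:(\R^m)^D\times\R^s\to T^D\times\R^s.$$
The target is a polyhedron of dimension $(m-1)D+s=k$. Let $x_1,\dots,x_D$ denote the components of $x$ in the factors $\R^m$. If $f(x)=f(x')$, then lemma~\ref{rays} and the Cauchy--Schwarz inequality give
\begin{equation}\label{product}
\langle x,x'\rangle\geqslant|f(x)|^2-\frac1m\sum_{i=1}^D|x_i||x_i'|\geqslant-\frac{|x||x'|}m.
\end{equation}
On $S^n$ this says that the angle between $x$ and $x'$ is at most $\theta_m$. On $B^N$ it gives
\begin{equation}\label{ball}
|x-x'|^2\leqslant|x|^2+|x'|^2+\frac2m|x||x'|\leqslant\lambda_m^2.
\end{equation}
For $k=n-1$ we have $m=\lfloor N/2\rfloor=\lceil n/2\rceil$, as needed in theorems~\ref{codim1} and~\ref{codim1}'.
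\end{proof}

\section{``Prime Power'' Case: filling in the ball}\label{prime_section}

Call a tuple of points of $S^n$ (repetitions are allowed) \emph{balanced} if its convex hull contains the origin. Both of our lower bounds come from finding a short balanced tuple in one fiber. This suffices by the computation behind Jung's theorem:

\begin{lem}\label{jung}
A balanced $q$-tuple, $q\geqslant2$, contains two points at angular distance at least $\theta_{q-1}$, that is, at Euclidean distance at least $\lambda_{q-1}$.
\end{lem}

\begin{proof}
Let $\sum t_ix_i=0$ be a convex combination and let $c=\min_{i\neq j}\langle x_i,x_j\rangle$. Then
$$0=\Bigl|\sum t_ix_i\Bigr|^2\geqslant c+(1-c)\sum t_i^2\geqslant c+\frac{1-c}q,$$
so $c\leqslant-1/(q-1)$.
\end{proof}

For a simplex $\tau$, let $\St(\tau)$ be the union of the open stars of its vertices. A simplicial map $f$ from a triangulation of $S^n$ to a finite complex will be called \emph{$q$-unbalanced} if no set $f^{-1}(\St(\tau))$ contains a balanced $q$-tuple. The usual approximation argument (as in \cite{bi}, Lemma 1) reduces us to such maps.

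\begin{lem}\label{simp}
If some map $f_0:S^n\to P^k$ has no balanced $q$-tuple in any fiber, then there is a $q$-unbalanced map to a complex of dimension at most $k$.
\end{lem}

\begin{proof}
We may assume that $P$ is finite, and we fix a metric on it. Balanced $q$-tuples form a compact set, so there is $\eta>0$ such that the $f_0$-image of each of them has diameter greater than $5\eta$. Subdivide $P$ into simplices of diameter at most $\eta$, and let $f$ be a simplicial approximation of $f_0$. Then $f$ is $\eta$-close to $f_0$ and $\diam\St(\tau)\leqslant3\eta$. Hence the $f_0$-image of $f^{-1}(\St(\tau))$ has diameter at most $5\eta$.
\end{proof}

For the rest of this section $q=p^r$ is a prime power, $k<n$, and $f:S^n\to P^k$ is $q$-unbalanced. Chains and cohomology have coefficients in $\F_p$. The group $G=(\Z/p)^r$ acts on $q$-fold products by permuting the factors simply transitively.

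View $B=B^N$ as the triangulated $S^n$ with a single $N$-cell $e$ attached, and give $B^q$ and $P^q$ the product cell structures. We single out two sets of cells.
\begin{itemize}
\item $Y\subset P^q$ is the union of the cells $\tau_1\times\dots\times\tau_q$ such that no vertex of $P$ belongs to all the $\tau_i$.
\item $X\subset B^q$ is the union of the cells $\sigma_1\times\dots\times\sigma_q\neq e^q$ such that no vertex of $P$ belongs to all the simplices $f(\sigma_i)$ with $\sigma_i\neq e$.
\end{itemize}
Both conditions pass to faces, so $X$ and $Y$ are $G$-invariant subcomplexes.

Following \cite{bi}, we would like to extend $f$ over $B$ while keeping the target $k$-dimensional. This can be impossible: the Hopf map $S^3\to S^2$ remains essential in every 2-complex containing $S^2$. However, the fundamental class of $\partial B$ does die in $P$, and this gives the following substitute.

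\begin{lem}\label{fill}
There is an equivariant chain map $\Phi:C_*(B^q)\to C_*(P^q)$ that sends vertices to vertices and sends $C_*(X)$ into $C_*(Y)$.
\end{lem}

\begin{proof}
Define $\varphi:C_*(B)\to C_*(P)$ as $f_\#$ on the simplices of $S^n$, and set $\varphi(e)=0$. This is a chain map, because $f_\#(\partial e)\in C_n(P)=0$. Its tensor power $\Phi=\varphi^{\otimes q}$ commutes with permutations of the factors. A cell of $X$ with a factor $e$ is sent to zero. Any other cell of $X$ is sent to zero or to $\pm f(\sigma_1)\times\dots\times f(\sigma_q)$, which is a cell of $Y$.
\end{proof}

What we gain by filling in the ball is that $X$ receives a sphere of high dimension.

\begin{lem}\label{test}
Let $\Sigma$ be the unit sphere of the space $\{(y_1,\dots,y_q)\in(\R^N)^q:\sum y_i=0\}$, so that $\dim\Sigma=(q-1)N-1$. There is an equivariant map $\Sigma\to X$.
\end{lem}

\begin{proof}
The points $y_i$ of a tuple $y\in\Sigma$ are not all equal, so the smallest ball containing them has radius $R(y)>0$. Its center $o(y)$ and its radius depend continuously on $y$ and do not depend on the order of the points. Setting $x_i=(y_i-o(y))/R(y)$, we get an equivariant map $\Sigma\to B^q$.

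The center of the smallest enclosing ball lies in the convex hull of the points that are on its boundary. So the points $x_i$ that lie on $S^n$ form a balanced tuple, which we can bring to length $q$ by repetitions. Let $\sigma_i$ be the smallest cell containing $x_i$. For $\sigma_i\neq e$ the point $f(x_i)$ lies in the interior of $f(\sigma_i)$. If these simplices had a common vertex $w$, our balanced tuple would lie in $f^{-1}(\St(w))$, which is excluded. Hence $\sigma_1\times\dots\times\sigma_q\subset X$.
\end{proof}

The last ingredient is the localization theorem. We need it for chain maps, so we recall the standard proof. Let $EG$ be a contractible CW-complex on which $G$ acts by freely permuting the cells.

\begin{lem}\label{localize}
There is no equivariant chain map $C_*(EG)\to C_*(Y)$ that sends vertices to vertices.
\end{lem}

\begin{proof}
For a non-negatively graded complex $C$ of $\F_p[G]$-modules, let $H_G^*(C)$ be the cohomology of $\Hom_G(C_*(EG)\otimes C,\F_p)$. It is a module over $H^*(G)$, naturally in $C$, and short exact sequences of complexes give long exact sequences of modules.

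Let $\omega\in H^*(G)$ be the product of the Bocksteins of all non-zero elements of $H^1(G)=\Hom(G,\F_p)$. The Bocksteins of a basis generate a polynomial subring, so $\omega$ is not nilpotent. On the other hand, $\omega$ restricts to zero on each proper subgroup, since some non-zero homomorphism $G\to\F_p$ vanishes there.

A $G$-invariant cell of $P^q$ has the form $\tau^q$ and is not in $Y$. So each $C_j(Y)$ is a sum of modules induced from proper subgroups, and by Shapiro's lemma $\omega$ annihilates $H_G^*(C_j(Y))$. By induction over the skeleta, $\omega^{qk+1}$ annihilates $H_G^*(C_*(Y))$. A chain map as in the statement would pull the class of the augmentation back to $1\in H^*_G(C_*(EG))=H^*(G)$, and we would get $\omega^{qk+1}=0$.
\end{proof}

\begin{proof}[Proof of theorems~\ref{steps} and~\ref{steps}']
It remains to prove the lower bounds. We claim that every map $S^n\to P^k$ has a balanced $q$-tuple in some fiber. By lemma~\ref{jung} this gives the bound for the sphere, and also for the ball, by restricting maps to the boundary.

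If the claim fails, lemma~\ref{simp} provides a $q$-unbalanced map $f$, and the three lemmas above apply to it. Since $q\geqslant m+1>N/(N-k)$, we have $(q-1)N>qk$, that is, $\dim\Sigma\geqslant qk$. Thus $\Sigma$ is $(qk-1)$-connected. Working with one free orbit of cells at a time, we construct an equivariant map from the skeleton $EG^{(qk)}$ to $\Sigma$, and hence to $X$ by lemma~\ref{test}. In the same way we deform it within $X$ to a cellular map, and then extend it to an equivariant cellular map $u:EG\to B^q$, using that $B^q$ is contractible.

Now consider $\Phi\circ u_\#:C_*(EG)\to C_*(P^q)$. Cells of dimension at most $qk$ are sent into $C_*(Y)$ by lemma~\ref{fill}. Cells of higher dimension are sent to zero, because $\dim P^q\leqslant qk$. So this chain map takes values in $C_*(Y)$, contrary to lemma~\ref{localize}.
\end{proof}

\section{``Codimension One'' Case: joining the fibers}\label{codim_section}

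When $k=n-1$ no symmetry is needed. The idea is that the fibers of a map can always be made connected, and the $q$-fold join of a connected fiber is connected enough for fiber contraction to work inside it.

\begin{lem}\label{joins}
If $2q\geqslant n+2$, then every map $S^n\to P^{n-1}$ has a balanced $q$-tuple in some fiber.
\end{lem}

\begin{proof}
Otherwise lemma~\ref{simp} gives a $q$-unbalanced map $f:S^n\to P^{n-1}$. Cover $S^n$ by the connected components of the open sets $f^{-1}(\St(w))$, where $w$ runs over the vertices of $P$ and each component is labeled by its $w$. Let $Q$ be the nerve of this cover. Members of the cover with a common point have distinct labels, and these labels span a simplex of $P$. Therefore $\dim Q\leqslant n-1$. For a simplex $\tau$ of $Q$, let $V_\tau\subset S^n$ be the union of the corresponding members. This set is open and connected, it grows with $\tau$, and it contains no balanced $q$-tuple.

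Send a vertex $v$ of $S^n$ to the component of $f^{-1}(\St(f(v)))$ that contains $\St(v)$. This defines a simplicial map $\phi:S^n\to Q$, and $\sigma\subset V_{\phi(\sigma)}$ for every closed simplex $\sigma$ of $S^n$.

Inside the $q$-fold join $S^n*\dots*S^n$ consider the subspaces
$$J_\tau:=V_\tau*\dots*V_\tau\qquad\text{and}\qquad J:=\bigcup_\tau J_\tau.$$
A join of $q$ non-empty path-connected spaces is $(2q-2)$-connected (\cite{milnor}, Lemma 2.3), so every $J_\tau$ is $n$-connected. Since no $V_\tau$ contains a balanced $q$-tuple, evaluating formal convex combinations gives a map $b:J\to\R^N\setminus\{0\}$. If $\iota:S^n\to J$ is the inclusion as the first factor of the join, then $b\circ\iota$ is the standard inclusion $S^n\subset\R^N\setminus\{0\}$. Hence $\iota$ is non-zero on $H_n(\,\cdot\,;\Z)$.

By induction over the skeleta of $Q$, construct a map $s:Q\to J$ with $s(\tau)\subset J_\tau$ for all $\tau$. Both $\iota$ and $s\circ\phi$ send each simplex $\sigma$ into $J_{\phi(\sigma)}$. A second induction gives a homotopy between them that sends $\sigma\times[0,1]$ into $J_{\phi(\sigma)}$: at each step the obstruction lies in $\pi_{\dim\sigma}(J_{\phi(\sigma)})=0$. So $\iota$ factors up to homotopy through $Q$, while $H_n(Q;\Z)=0$. This is a contradiction.
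\end{proof}

\begin{proof}[Proof of theorems~\ref{codim1} and~\ref{codim1}']
Apply lemmas~\ref{joins} and~\ref{jung} with $q=\lceil n/2\rceil+1$; in the case of the ball, apply them to the restriction of a map to $S^n$. The resulting lower bounds $\theta_{\lceil n/2\rceil}$ and $\lambda_{\lceil n/2\rceil}$ match the upper bounds of Section~\ref{upper_section}.
\end{proof}

\begin{rem}
Let $M^n$ be a closed oriented Riemannian manifold with a 1-Lipschitz map to $S^n$ of non-zero degree, and call a tuple in $M$ balanced if its image is. The proofs of lemmas~\ref{simp} and~\ref{joins} apply to $M$, with $b\circ\iota$ now being the given map. Thus $\UW_{n-1}(M)\geqslant\theta_{\lceil n/2\rceil}$, and the round sphere has the least codimension one width among all such manifolds.
\end{rem}

\section{Counterexamples}\label{counter_section}

We now prove theorem~\ref{counter}. The width of the product map of Section~\ref{upper_section} is attained on a single fiber, along the edges of regular $m$-simplices. We will add $\ell$ coordinates to the map so that none of these simplices has all of its vertices in one fiber. After that, all the longest distances can be decreased at once by a small isotopy.

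\subsection{The prime power condition in theorem~\ref{steps}}

Let $m,q,D,\ell$ be as in theorem~\ref{counter}, so that $q=m+1$ and $\ell\geqslant4$. Write $[q]=\{1,\dots,q\}$. Let $f=h\times\dots\times h:(\R^m)^D\to T^D$, and let $U=f^{-1}(0)\cap S^n$. By lemma~\ref{rays}, the points of $U$ are
$$x(a,\alpha):=(a_1v_{\alpha_1},\dots,a_Dv_{\alpha_D}),\qquad a\in\Delta:=\{a\in\R^D_{\geqslant0}:|a|=1\},\quad\alpha_i\in[q].$$
We call $a$ the \emph{weight} of the point and $\alpha_i$ its $i$-th \emph{color}; the color is defined only when $a_i>0$. Two points of $U$ are \emph{opposite} if they have the same weight $a$ and their $i$-th colors differ whenever $a_i>0$. A \emph{clique} is a set of $q$ pairwise opposite points.

Two points $x,x'\in B^N$ in one fiber of $f$ are at distance exactly $\lambda_m$ if and only if they are opposite points of $U$. Indeed, equality in~(\ref{ball}) forces $|x|=|x'|=1$. Equality in~(\ref{product}) then forces $f(x)=0$, equal weights, and different colors. The converse is immediate.

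We need two lemmas, which are proved in the next two subsections.

\begin{lem}\label{separate}
There is a map $g:U\to\R^\ell$ such that
\begin{itemize}
\item[a)] $g$ is not constant on any clique, and
\item[b)] $g$ is not constant on any set of $q+2$ distinct points of the same weight.
\end{itemize}
\end{lem}

\begin{lem}\label{push}
For such $g$, let $\mathcal E$ be the compact set of opposite pairs $(x,x')$ with $g(x)=g(x')$. There is a smooth vector field $\xi$ on $B^N$, tangent to $S^n$, such that
\begin{equation}\label{closer}
\langle\xi(x),x'\rangle+\langle x,\xi(x')\rangle>0\qquad\text{for all }(x,x')\in\mathcal E.
\end{equation}
\end{lem}

\begin{proof}[Proof of theorem~\ref{counter}]
We have $N/(N-k)=mD/(D-\ell)$. This is at least $m$, and it is less than $m+1$ because $D>q\ell$.

Extend $g$ to $B^N$ and consider $F=(f,g):B^N\to T^D\times\R^\ell$. The target has dimension $(m-1)D+\ell=k$. On the compact set $\mathcal P$ of pairs with $F(x)=F(x')$ we have $|x-x'|\leqslant\lambda_m$, with equality exactly on $\mathcal E$. Let $\phi_t:B^N\to B^N$ be the flow of $\xi$. Since $\xi$ is tangent to $S^n$, on $\mathcal E$ we have
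$$\frac d{dt}\Big|_{t=0}|\phi_t(x)-\phi_t(x')|^2=-2\bigl(\langle\xi(x),x'\rangle+\langle x,\xi(x')\rangle\bigr)<0.$$
By compactness the derivative stays negative for all small $t$ on a fixed open neighborhood of $\mathcal E$ in $\mathcal P$. Outside this neighborhood $|x-x'|$ is bounded away from $\lambda_m$. Therefore $\W(F\circ\phi_t^{-1})<\lambda_m$ for small $t>0$. The restriction of this map to $S^n$ has angular width less than $\theta_m$.
\end{proof}

\subsection{Separating the cliques}

The assumption on $q$ enters only through the following result, which we quote from (\cite{aks}, Theorem 2.2). Let the symmetric group $\mathfrak S_q$ act on $(\R^2)^q$ by permuting the factors.

\begin{lem}\label{aks}
If $q$ is not a prime power and $E$ is a finite simplicial complex with a free simplicial action of $\mathfrak S_q$, then there is an equivariant map $E\to(\R^2)^q\setminus\{(z,\dots,z):z\in\R^2\}$.
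\end{lem}

We also use general position in the following form. Let $L:V\to V'$ be a linear map of Euclidean spaces, and let $\zeta$ be a locally Lipschitz map to $V'$ from a manifold of dimension less than the rank of $L$. Then $Lw$ is not a value of $\zeta$ for almost every $w\in V$, because the image of $\zeta$ has Hausdorff dimension less than $\dim L(V)$.

\begin{proof}[Proof of lemma~\ref{separate}]
An ordered clique is given by a weight $a$ together with a permutation of $[q]$ for each $i$ with $a_i>0$. So the space $E\subset U^q$ of ordered cliques is the $D$-fold join of $\mathfrak S_q$, and lemma~\ref{aks} applies to it. Including $\R^2$ in $\R^\ell$ and subtracting the mean, we get a nowhere zero equivariant map
$$\psi:E\to\Bigl\{(z_1,\dots,z_q)\in(\R^\ell)^q:\sum z_j=0\Bigr\}.$$
After a polynomial approximation followed by averaging over $\mathfrak S_q$, we may assume that $\psi$ is Lipschitz. In place of a) we will achieve a stronger condition:
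\begin{itemize}
\item[a')] for every ordered clique $(x_1,\dots,x_q)$, the tuple $(g(x_1),\dots,g(x_q))$ with its mean subtracted is not a non-positive multiple of $\psi(x_1,\dots,x_q)$.
\end{itemize}
By equivariance, this condition does not depend on the ordering of the clique.

We construct $g$ by induction over the faces $\Delta_I=\{a\in\Delta:a_i=0\text{ for }i\notin I\}$, in order of increasing dimension. Fix a non-empty $I$, and let $V$ be the Euclidean space of functions $[q]^I\to\R^\ell$. Over $\Delta_I$ we encode $g$ by the map
$$\gamma:\Delta_I\to V,\qquad\gamma(a)(\alpha)=g(x(a,\alpha)).$$
By induction $\gamma$ is already defined and Lipschitz on $\partial\Delta_I$ (which is empty if $|I|=1$), and a') and b) hold for these weights. For interior $a$ the points $x(a,\alpha)$, $\alpha\in[q]^I$, are distinct. So any Lipschitz extension of $\gamma$ to $\Delta_I$ defines an extension of $g$, and we have to choose one that satisfies a') and b).

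For $c\subset[q]^I$, let $\pr_c$ be the orthogonal projection of $V$ onto the functions that are supported on $c$ and have zero sum. Its kernel consists of the functions that are constant on $c$. Call $c$ a \emph{pattern} if each coordinate maps it bijectively onto $[q]$. The cliques of weight $a\in\Delta_I$ are the sets $\{x(a,\alpha):\alpha\in c\}$ for patterns $c$. Evaluating $\psi$ on them gives nowhere zero Lipschitz maps $\psi_c:\Delta_I\to\pr_c(V)\subset V$. Condition a') says that all the compact sets
$$Z_c(\gamma):=\{a\in\Delta_I:\pr_c\gamma(a)\in\R_{\leqslant0}\,\psi_c(a)\}$$
are empty. For any extension $\gamma$ they lie in the interior of $\Delta_I$.

Any $q-1$ elements of a pattern determine the last one, so distinct patterns $c,c'$ satisfy $|c\cup c'|\geqslant q+2$. The rank of $(\pr_c,\pr_{c'})$ is $(|c\cup c'|-1)\ell$ if they intersect, and $2(q-1)\ell$ if they do not. In both cases
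\begin{equation}\label{rank}
\operatorname{rank}(\pr_c,\pr_{c'})\geqslant(q+1)\ell\geqslant D+3.
\end{equation}

First we make the different patterns independent of each other. Take any Lipschitz extension $\gamma_0$, put $\rho(a)=\prod_{i\in I}a_i$, and let $\gamma_1=\gamma_0+\rho w$ with $w\in V$. For distinct patterns $c,c'$ consider the equations
\begin{equation}\label{generic}
\pr_c\gamma_1(a)=s\,\psi_c(a),\qquad\pr_{c'}\bigl(\gamma_1(a)+t\,\psi_c(a)\bigr)=s'\,\psi_{c'}(a),
\end{equation}
where $a$ is interior and $s,s',t\in\R$. After division by $\rho(a)$ they express $(\pr_cw,\pr_{c'}w)$ as a locally Lipschitz function of $(a,s,s',t)$, that is, of at most $D+2$ variables. By~(\ref{rank}) we can choose $w$ so that~(\ref{generic}) has no solutions for any $c\neq c'$. Taking $t=0$, we see that the sets $Z_c:=Z_c(\gamma_1)$ are pairwise disjoint.

Next we remove these sets. Choose $K$ greater than all the ratios $|\gamma_1(a)|/|\psi_c(a)|$. Since~(\ref{generic}) has no solutions, by compactness the sets $Z_c$ have disjoint open neighborhoods $O_c$ in the interior of $\Delta_I$ such that
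\begin{equation}\label{safe}
\pr_{c'}\bigl(\gamma_1(a)+t\,\psi_c(a)\bigr)\notin\R\,\psi_{c'}(a)\qquad\text{for }a\in O_c,\ t\in[0,K],\ c'\neq c.
\end{equation}
Take Lipschitz functions $\chi_c:\Delta_I\to[0,1]$ that are supported in $O_c$ and equal to 1 on $Z_c$, and set
$$\gamma_2:=\gamma_1+K\sum_c\chi_c\psi_c.$$
Suppose that $a\in Z_c(\gamma_2)$. By~(\ref{safe}), the point $a$ is not in $O_{c'}$ for any $c'\neq c$. Hence
$$\pr_c\gamma_1(a)+K\chi_c(a)\psi_c(a)\in\R_{\leqslant0}\,\psi_c(a).$$
It follows that $a\in Z_c$, so $\chi_c(a)=1$, and then $|\pr_c\gamma_1(a)|\geqslant K|\psi_c(a)|$. This contradicts the choice of $K$. Thus $\gamma_2$ satisfies a').

Finally, let $\gamma=\gamma_2+\rho w'$. If $w'\in V$ is small, then a') still holds, by compactness of $\Delta_I$. For a subset $c\subset[q]^I$ of size $q+2$, the rank of $\pr_c$ is $(q+1)\ell>\dim\Delta_I$. So for almost every $w'$ we have $\pr_c\gamma(a)\neq0$ for all such $c$ and all interior $a$. This is condition b), and the induction step is complete.
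\end{proof}

\subsection{Shrinking the fibers}

\begin{proof}[Proof of lemma~\ref{push}]
Let $\kappa:U\to\Delta\times\R^\ell$ record the weight of a point and the value of $g$ at it. The two points of a pair in $\mathcal E$ lie in one fiber of $\kappa$. We first construct tangent vectors satisfying~(\ref{closer}) on a single fiber $A$. By lemma~\ref{separate}, this fiber has at most $q+1$ points and contains no clique. Fix an index $i$ for which the common weight of its points has $a_i>0$. In what follows, ``color'' means the $i$-th color.

We claim that every non-empty $A'\subset A$ has a point $x$ that misses some color $j$, in the sense that neither $x$ nor any point of $A'$ opposite to $x$ has color $j$. Suppose not. Then all $q$ colors occur in $A'$, and since $|A'|\leqslant q+1$, at least $q-1$ of them occur only once. A point whose color occurs only once must be opposite to every other point of $A'$. Choosing one point of each color, we get a clique, which is impossible.

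Now we define $\xi$ on subsets $A'\subset A$ by induction on their size. Take $x$ and $j$ as in the claim, let $j_0$ be the color of $x$, and suppose that $\xi$ satisfies~(\ref{closer}) on $A'\setminus\{x\}$. Let $u$ be the vector $-(v_{j_0}+mv_j)$, placed in the $i$-th factor of $(\R^m)^D$. Then
$$\langle u,x\rangle=0,\qquad\text{and}\qquad\langle u,x'\rangle=a_i\,\frac{m+1}m>0\quad\text{for all $x'\in A'$ opposite to $x$}.$$
So we can take $\xi(x)$ to be a large positive multiple of $u$.

It remains to patch the fibers together. For $z\in\kappa(U)$, extend the vectors chosen on $\kappa^{-1}(z)$ to a continuous tangent field $\xi_z$ on $S^n$. The pairs of $\mathcal E$ on which $\xi_z$ violates~(\ref{closer}) form a compact set, and none of them lies over $z$. So $\xi_z$ works for all the pairs lying over some neighborhood of $z$. Take a finite partition of unity $\{\beta_z\}$ on $\kappa(U)$ subordinate to these neighborhoods, and put
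$$\xi(x):=\sum_z\beta_z(\kappa(x))\,\xi_z(x),\qquad x\in U.$$
The coefficients agree at the two points of any pair in $\mathcal E$, so~(\ref{closer}) holds. Since $\mathcal E$ is compact, it continues to hold for all fields uniformly close to $\xi$ on $U$. Approximate $\xi$ by a smooth field $\xi'$ on $\R^N$. Then $\xi'(x)-\langle\xi'(x),x\rangle x$ is smooth, tangent to $S^n$, and close to $\xi$ on $U$, so it is the required field.
\end{proof}

\end{document}
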